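\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\NC}{\mathbf{NC}_1}
\newcommand{\Crss}{\mathcal C_{rss}}
\newcommand{\Quot}{\mathbf{Quot}(\mathcal C_{rss})}
\newcommand{\ball}{\mathfrak B}

\begin{document}

\title[Primeness for exact groups with quasi-cocycles]{A short proof of primeness for von Neumann algebras of exact groups with quasi-cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

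\begin{abstract}
Chifan, Kida and Pant proved that if $\G$ is finite-by-$(\NC\cap\Quot)$, then two commuting diffuse subalgebras of a corner of $L(\G)$ always generate a subalgebra of infinite index. We give a short proof based on spectral gap and truncation of Fourier series. It needs no induction, deformation, intertwining or classification of normalizers. The hypothesis $\Quot$ is used only to know that $\G$ is exact. Thus the conclusion holds for every exact group in $\NC$, including mapping class groups of arbitrary genus and $\mathrm{Out}(\mathbb F_n)$.
\end{abstract}

\maketitle

\section{Introduction}

A von Neumann algebra is \emph{prime} if it is not the tensor product of two diffuse von Neumann algebras. The first prime II$_1$ factors were found by Popa \cite{Po83}, and the first separable ones, the free group factors, by Ge \cite{Ge98}. Ozawa's solidity theorem \cite{Oz04} extended primeness to the factors of icc hyperbolic groups. Popa then recovered solidity of the free group factors by a spectral gap argument \cite{Po07}, and Peterson \cite{Pe09} treated the non-amenable icc groups with positive first $\ell^2$-Betti number by means of $1$-cocycles.

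Many negatively curved groups carry quasi-cocycles but no useful cocycles. Chifan and Sinclair \cite{CS13} showed that spectral gap remains available for quasi-cocycles on exact groups. When the quasi-cocycle is not proper, however, it is hard to pass from information about two commuting algebras to information about the algebra they generate.

Chifan, Kida and Pant \cite{CKP14} overcame this for groups which are also iterated extensions of suitable simpler groups. Their proof is an induction on the number of extensions. It combines the theorems on normalizers of Popa and Vaes \cite{PV14a,PV14b} and Ioana \cite{Io15} with intertwining techniques and an analysis of Gaussian deformations. They conjectured that the quasi-cocycle alone should suffice \cite[Conjecture 8.2]{CKP14}. De Santiago and Pant \cite{dSP18} later classified the tensor decompositions for icc iterated extensions without using a quasi-cocycle, again through the theorems on normalizers. For relatively hyperbolic groups, further cases of the conjecture were obtained in \cite{AACK25}, and Chifan, Toyosawa and Yang \cite{CTY26} settled the finitely generated exact case by proving relative bi-exactness.

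\subsection{Statements of main results}
We work with the following class of groups from \cite{CKP14}. The terms are recalled in Section \ref{sec:groups}.

\begin{definition}
A group belongs to $\NC$ if it is non-amenable and has an unbounded quasi-cocycle with values in a mixing, weakly-$\ell^2$ orthogonal representation.
\end{definition}

\begin{main}\label{main}
Let $\G$ be an exact group in $\NC$ and let $p\in L(\G)$ be a nonzero projection. If $B,C\subseteq pL(\G)p$ are commuting diffuse von Neumann subalgebras, then $B\vee C$ has infinite Pimsner--Popa index in $pL(\G)p$. In particular, $L(\G)$ is prime.
\end{main}

This is the conjecture above for exact groups. It contains the main theorem of \cite{CKP14} in full:

\begin{maincor}[{\cite[Theorem A]{CKP14}}]\label{ckp}
The conclusions of Theorem \ref{main} hold for every finite-by-$(\NC\cap\Quot)$ group $\G$. In particular, $L(\G)\not\cong L(\Omega\times\Sigma)$ for all infinite groups $\Omega$ and $\Sigma$.
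\end{maincor}

Here is the idea of the proof. Call a sequence in $\ell^2(\G)$ \emph{tempered} if, in the limit, the left-right action of $\G\times\G$ on it is dominated by the regular representation of $\G\times\G$. We may assume that $C$ has spectral gap, and then the unit ball of $B$ is asymptotically orthogonal to every tempered sequence. We apply this fact twice.

First, bounded sequences supported where the quasi-cocycle $q$ tends to infinity are tempered. So a weakly null sequence of unitaries $b_n\in B$ is close in $\|\cdot\|_2$ to a sequence $\xi_n$ supported where $q$ is bounded. Second, if $\|q(g)\|$ is large, then a counting argument shows that $\xi_nu_g\xi_n$ is tempered. For $b\in B$ and $c\in C$ we have $b_n(bc)b_n=(b_nbb_n)c$, so
\[
\langle b_nxb_n,\xi_nu_g\xi_n\rangle\to0
\]
for $x=bc$. Being an exact limit, this extends by linearity and density to all $x\in B\vee C$. But the left side is close to $\langle b_nxb_n,b_nu_gb_n\rangle=\langle x,u_g\rangle$. Hence $u_g$ is almost orthogonal to $B\vee C$, which rules out finite index.

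Several of the ingredients are known. The orthogonality principle is a form of the arguments of Ozawa \cite{Oz04} and Popa \cite{Po07}, and the use of local reflexivity in it is Ozawa's. The conclusion of its first application is due to Chifan and Sinclair \cite{CS13}. The counting argument refines the observation of Chifan, Sinclair and Udrea \cite[Proposition 2.1]{CSU16} that the balls of $q$ behave like malnormal subgroups. Chifan, Das and Sun \cite[Section 2.3]{CDS23} combined that observation with truncations of weakly null unitaries to study subalgebras normalized by $\G$. The new point is the second application of spectral gap, to $\xi_nu_g\xi_n$. Its closest relative known to us is the analysis of products of peripheral cosets in \cite{CTY26}. All the steps are proved below. The only outside results needed are the classical facts in Section \ref{sec:facts}.

\subsection{Notations}
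Groups are countable and discrete. We write $M=L(\G)\subset\ell^2(\G)$, with canonical unitaries $u_g$, trace $\tau$ and inner product $\langle x,y\rangle=\tau(y^*x)$. For $S\subseteq\G$, the orthogonal projection onto $\ell^2(S)$ is denoted by $P_S$. The unit ball of an algebra $A$ is $(A)_1$. The element $\bar x\in M$ is obtained by conjugating the Fourier coefficients of $x$. Tensor products of operators carry the minimal norm.

Von Neumann subalgebras $N\subseteq pMp$ have unit $p$. We let $E_N:M\to N$ be the compression by $p$ followed by the trace preserving conditional expectation. It is the restriction to $M$ of the orthogonal projection onto $L^2(N)$. The Pimsner--Popa index \cite{PP86} is
\[
[pMp:N]=\sup\big\{\|x\|_2^2/\|E_N(x)\|_2^2\,:\,0\neq x\in(pMp)_+\big\}.
\]

\section{Some Preliminaries on Index and Spectral Gap}

\subsection{Amenability and exactness}\label{sec:facts}
We use the following results.

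\begin{enumerate}
\item[(F1)] (Connes \cite{Co76}; Haagerup \cite[Lemma 2.2]{Ha85}.) If a finite von Neumann algebra $C$ is not amenable, then there are a nonzero central projection $r\in C$ and unitaries $c_1,\dots,c_k$ of $Cr$ such that
\begin{equation}\label{gap}
\Big\|\sum_{i=1}^kc_i\otimes\bar c_i\Big\|<k.
\end{equation}
\item[(F2)] (Connes \cite{Co76}.) Two commuting amenable subalgebras of $pMp$ generate an amenable algebra. If $N\subseteq pMp$ is amenable, then $\sum_i\|x_i\|_2^2\le\|\sum_ix_i\otimes\bar x_i\|$ for every finite family $x_i\in N$.
\item[(F3)] (Kesten \cite{Ke59}.) If $\G$ is non-amenable, then the norm $\|\frac1m\sum_{i=1}^mu_{g_i}\|$ is arbitrarily small for suitable $m$ and $g_1,\dots,g_m\in\G$, repetitions being allowed.
\item[(F4)] (Kirchberg; see \cite[Chapter 9]{BO08}.) If $\G$ is exact, then $A=C^*_r(\G)$ is locally reflexive. That is, for every finite dimensional operator system $\mathcal E\subset A^{**}$, the inclusion $\mathcal E\to A^{**}$ is a point-ultraweak limit of contractive completely positive maps $\mathcal E\to A$.
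\item[(F5)] (Kirchberg and Wassermann \cite{KW99}.) Exactness of groups passes to subgroups and to extensions. Finite groups are exact, so it is also invariant under commensurability.
\end{enumerate}

\subsection{Finite index inclusions}
The next lemma is a form of the familiar fact that an algebra intertwines into each of its finite index subalgebras. We prove it directly from the definition of the index.

\begin{lem}\label{index}
Suppose that $N\subseteq pMp$ has finite index. Then there are $a\in(pMp)_+$ and $\delta>0$ such that, for all $m\ge1$ and $g_1,\dots,g_m\in\G$,
\begin{equation}\label{lower}
\frac1{m^2}\sum_{i,j=1}^m\|E_N(au_{g_i^{-1}g_j}a)\|_2^2\ge\delta.
\end{equation}
Moreover, if $\G$ is non-amenable then so is $N$.
\end{lem}

\begin{proof}
Let $\kappa=[pMp:N]$. The quadratic form $Q(y)=\kappa\|E_N(y)\|_2^2-\|y\|_2^2$ is nonnegative on $(pMp)_+$. Let $s\ge0$ be its infimum over the positive elements of trace $1$, so that $Q(y)\ge s\tau(y)^2$ for all $y\in(pMp)_+$. Choose $x\in(pMp)_+$ with $\tau(x)=1$ and $Q(x)\le s+\frac14$, and put $a=x^{1/2}$.

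Let $h\in(M)_1$ be self-adjoint and put $d=aha$. Then $x\pm d\in(pMp)_+$, and the parallelogram law gives
\[
Q(x)+Q(d)=\tfrac12\big(Q(x+d)+Q(x-d)\big)\ge s\big(1+\tau(d)^2\big)\ge s.
\]
So $Q(aha)\ge-\frac14$. Adding these inequalities for the real and imaginary parts of a unitary $u\in M$, we get $Q(aua)\ge-\frac12$, that is,
\[
\kappa\|E_N(aua)\|_2^2\ge\tau(xu^*xu)-\tfrac12.
\]
The average of $\tau(xu^*xu)$ over the $m^2$ unitaries $u=u_{g_i^{-1}g_j}$ is equal to $\|\frac1m\sum_iu_{g_i}xu_{g_i}^*\|_2^2$, which is at least $\tau(x)^2=1$. This proves \eqref{lower} with $\delta=1/(2\kappa)$.

Now assume that $N$ is amenable. The map $y\mapsto E_N(aya)$ is completely positive, with norm at most $\|a\|^2$. By (F2) and Fell's absorption principle, the left side of \eqref{lower} is at most
\[
\|a\|^4\Big\|\frac1{m^2}\sum_{i,j}u_{g_i^{-1}g_j}\otimes u_{g_i^{-1}g_j}\Big\|=\|a\|^4\Big\|\frac1m\sum_iu_{g_i}\Big\|^2.
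\]
By (F3), $\G$ is amenable.
\end{proof}

\subsection{Spectral gap and tempered sequences}
Let $\G\times\G$ act on $\ell^2(\G)$ by $(s,t)\cdot\zeta=u_s\zeta u_t^*$, and extend this action linearly to $\mathbb C[\G\times\G]$. For $z=\sum z_{s,t}(s,t)$ in this group algebra, let $\|z\|_r=\|\sum z_{s,t}u_s\otimes u_t\|$ be its norm in the regular representation.

\begin{definition}
A sequence $(\zeta_n)$ in $\ell^2(\G)$ is \emph{tempered} if there is a constant $K$ such that
\[
\limsup_n\|z\cdot\zeta_n\|_2\le K\|z\|_r\qquad\text{for all }z\in\mathbb C[\G\times\G].
\]
\end{definition}

Taking $z=1$ shows that tempered sequences are bounded. It is also clear that left and right translates of tempered sequences are tempered.

\begin{lem}\label{orth}
Let $\G$ be exact, and suppose that $C\subseteq pMp$ contains unitaries satisfying \eqref{gap}. If $(\zeta_n)$ is tempered, $y_n\in(C'\cap pMp)_1$ and $x\in M$, then $\langle y_nx,\zeta_n\rangle\to0$.
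\end{lem}

\begin{proof}
Approximating $x$ in $\|\cdot\|_2$ by elements of $\mathbb C[\G]$, we may assume that $x=u_h$. Replacing $\zeta_n$ by $\zeta_nu_h^*$, we may then assume that $x=1$.

Fix $\ve>0$. After replacing the unitaries in \eqref{gap} by all their products of a large fixed length, we have $\|\frac1k\sum_ic_i\otimes\bar c_i\|<\ve$. View $M$ as a direct summand of $A^{**}$, where $A=C^*_r(\G)$. By (F4) there are contractive completely positive maps $\varphi$ into $A$, defined on an operator system containing the $c_i$, such that $\varphi(c_i)\to c_i$ weakly in $\ell^2(\G)$. Passing to a convex combination, we find one such $\varphi$ for which the contractions $a_i=\varphi(c_i)$ satisfy
\[
\|a_i-c_i\|_2<\ve\qquad\text{and}\qquad\Big\|\frac1k\sum_ia_i\otimes\bar a_i\Big\|<\ve.
\]
The second inequality holds because $\varphi\otimes\bar\varphi$ is contractive. By a small norm perturbation we may take the contractions $a_i$ in $\mathbb C[\G]$.

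Put $z=\frac1k\sum_ia_i\otimes\bar a_i\in\mathbb C[\G\times\G]$. Then $\|z^*\|_r<\ve$ and $z\cdot y=\frac1k\sum_ia_iya_i^*$. Since $c_iy_nc_i^*=y_n$, we have $\|z\cdot y_n-y_n\|_2\le2\ve$. Therefore
\[
|\langle y_n,\zeta_n\rangle|\le2\ve\|\zeta_n\|_2+\|z^*\cdot\zeta_n\|_2.
\]
Thus $\limsup_n|\langle y_n,\zeta_n\rangle|\le3K\ve$, where $K$ does not depend on $\ve$.
\end{proof}

\section{The Classes $\NC$ and $\Quot$}\label{sec:groups}

An orthogonal representation $\pi:\G\to\mathcal O(\mathcal H)$ is \emph{mixing} if all its matrix coefficients vanish at infinity. It is \emph{weakly-$\ell^2$} if it is weakly contained in the left regular representation. A \emph{quasi-cocycle} is a map $q:\G\to\mathcal H$ such that, for some $D\ge0$,
\[
\|q(gh)-q(g)-\pi_gq(h)\|\le D\qquad\text{for all }g,h\in\G.
\]
Applying this twice gives, for all $s,w,t\in\G$,
\begin{align}
\|q(swt)-q(s)-\pi_sq(w)-\pi_{sw}q(t)\|&\le2D,\label{three}\\
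\|q(swt)-\pi_sq(w)\|&\le\|q(s)\|+\|q(t)\|+2D.\label{equiv}
\end{align}
In particular, for fixed $s$ and $t$, we have $\|q(swt)\|\to\infty$ as $\|q(w)\|\to\infty$. We write $\ball_R=\{w\in\G:\|q(w)\|\le R\}$.

The class $\Crss$ of \cite[Section 2.3]{CKP14} consists of exact groups whose crossed products satisfy the Popa--Vaes dichotomy for normalizers. It contains the non-elementary hyperbolic groups and the non-amenable nontrivial free products of exact groups. A group lies in $\Quot$ if it is commensurable with the first term of a chain of surjections $\G_n\to\dots\to\G_1\to1$ whose kernels all lie in $\Crss$. We shall not use the dichotomy.

\begin{prop}\label{reduction}
Every finite-by-$(\NC\cap\Quot)$ group is exact and belongs to $\NC$.
\end{prop}

\begin{proof}
Let $\Omega\lhd\G$ be finite with $\G/\Omega\in\NC\cap\Quot$. Then $\G$ is non-amenable, and it is exact by (F5). Compose the representation and the unbounded quasi-cocycle of $\G/\Omega$ with the quotient map. The resulting representation of $\G$ is mixing because the quotient map is finite-to-one. It is weakly-$\ell^2$ because $\ell^2(\G/\Omega)$ is a subrepresentation of $\ell^2(\G)$.
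\end{proof}

\section{Tempered Sequences Arising From Quasi-cocycles}

Fix an orthogonal representation $\pi:\G\to\mathcal O(\mathcal H)$ and a quasi-cocycle $q$ with constant $D$. We construct tempered sequences in two ways, one for each hypothesis on $\pi$.

\begin{lem}\label{far}
Assume that $\pi$ is weakly-$\ell^2$. Every bounded sequence $(\zeta_n)$ with $\zeta_n\in\ell^2(\G\setminus\ball_n)$ is tempered.
\end{lem}

\begin{proof}
Put $\nu(w)=q(w)/\|q(w)\|$, and let $\nu(w)$ be any unit vector if $q(w)=0$. Consider the isometry $V:\ell^2(\G)\to\ell^2(\G)\otimes\mathcal H_{\mathbb C}$ and the representation $\sigma$ of $\G\times\G$ given by
\[
Vu_w=u_w\otimes\nu(w),\qquad\sigma(s,t)(u_w\otimes\eta)=u_{swt^{-1}}\otimes\pi_s\eta.
\]
Since $\pi$ is weakly-$\ell^2$, $\sigma$ is weakly contained in the permutation representation of the action $(s,t)(w,w')=(swt^{-1},sw')$. This action on $\G\times\G$ is free and transitive, so $\|\sigma(z)\|\le\|z\|_r$ for all $z\in\mathbb C[\G\times\G]$.

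Fix $s,t\in\G$. The vectors
\[
V\big((s,t)\cdot u_w\big)-\sigma(s,t)Vu_w=u_{swt^{-1}}\otimes\big(\nu(swt^{-1})-\pi_s\nu(w)\big),\qquad w\in\G,
\]
are pairwise orthogonal. By \eqref{equiv}, their norms tend to $0$ as $\|q(w)\|\to\infty$. It follows that $\|V(z\cdot\zeta_n)-\sigma(z)V\zeta_n\|\to0$ for every $z$, and so $\limsup_n\|z\cdot\zeta_n\|_2\le\|z\|_r\sup_n\|\zeta_n\|_2$.
\end{proof}

The second construction rests on the following counting lemma. It is essential that the set $F$ does not depend on $h$ and $h'$.

\begin{lem}\label{count}
Assume that $\pi$ is mixing. Let $R>0$ and let $g\in\G$ satisfy $\|q(g)\|>4R+6D$. Then there is a finite set $F\subset\G$ with the following property. For all $h,h'\in\G$ there is a finite set $L\subset\G$ such that, whenever $k,k',l,l'\in\ball_R\setminus L$,
\[
h\,kgk'\,h'=lgl'\quad\Longrightarrow\quad l^{-1}hk\in F.
\]
\end{lem}

\begin{proof}
Put $v=q(g)$, and define $\eta>0$ by $3\eta=\|v\|\,(\|v\|-4R-6D)$. By mixing, the sets
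\begin{align*}
F&=\{f\in\G:\langle\pi_fv,v\rangle\ge\eta\},\\
L&=\{k\in\G:|\langle q(h),\pi_{hk}v\rangle|>\eta\ \text{ or }\ |\langle\pi_{gk}q(h'),v\rangle|>\eta\}
\end{align*}
are finite. Suppose that $hkgk'h'=lgl'$ with $k,k',l,l'\in\ball_R\setminus L$. By \eqref{equiv}, the vectors $q(kgk')$ and $q(lgl')$ lie within $2R+2D$ of $\pi_kv$ and $\pi_lv$, respectively. Applying \eqref{three} to the product $h(kgk')h'$, we obtain
\[
\|q(h)+\pi_{hk}v+\pi_{hkgk'}q(h')-\pi_lv\|\le4R+6D.
\]
Taking the inner product with $\pi_{hk}v$ gives
\[
\langle\pi_{l^{-1}hk}v,v\rangle\ge3\eta-|\langle q(h),\pi_{hk}v\rangle|-|\langle\pi_{gk'}q(h'),v\rangle|\ge\eta.\qedhere
\]
\end{proof}

\begin{lem}\label{middle}
Let $\pi$, $R$ and $g$ be as in Lemma \ref{count}. Let $S_n\subset\ball_R$ be finite sets such that every element of $\G$ lies in only finitely many $S_n$. If $\xi_n\in\ell^2(S_n)$ and $\|\xi_n\|_2\le1$, then the sequence $(\xi_nu_g\xi_n)$ is tempered.
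\end{lem}

\begin{proof}
Let $z=\sum_{s,t\in T}z_{s,t}(s,t)$, where $T\subset\G$ is finite, and put
\[
\Theta_n=\sum_{s,t\in T}z_{s,t}\,u_s\xi_n\otimes\xi_nu_t^*\in\ell^2(\G\times\G).
\]
The representation $(s,t)(\xi\otimes\xi')=u_s\xi\otimes\xi'u_t^*$ is equivalent to the regular representation of $\G\times\G$, so $\|\Theta_n\|_2\le\|z\|_r$. The function $\Theta_n$ is supported on $X_n=TS_n\times S_nT^{-1}$, and $z\cdot(\xi_nu_g\xi_n)$ is obtained by summing it over the fibers of the map
\[
\mu:X_n\to\G,\qquad\mu(\alpha,\beta)=\alpha g\beta.
\]

Let $F$ be given by Lemma \ref{count}, and take $n$ so large that $S_n$ misses the sets $L$ attached to all $h,h'\in T^{-1}T$. We claim that each fiber of $\mu$ has at most $|F|$ points. Fix a point $(s_0l,l't_0^{-1})\in X_n$ and let $(sk,k't^{-1})$ be any point in the same fiber, where $s,t,s_0,t_0\in T$ and $k,k',l,l'\in S_n$. Then
\[
(s_0^{-1}s)\,kgk'\,(t^{-1}t_0)=lgl',
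\]
so $sk\in s_0lF$ by Lemma \ref{count}. A point of a fiber is determined by its first coordinate, which proves the claim.

By the Cauchy--Schwarz inequality, $\|z\cdot(\xi_nu_g\xi_n)\|_2\le|F|^{1/2}\|z\|_r$ for all large $n$, and $|F|$ does not depend on $z$.
\end{proof}

\section{Primeness Results for Exact Groups in $\NC$}

We first show that group elements on which $q$ is large are almost orthogonal to $B\vee C$.

\begin{theorem}\label{decay}
Let $\G$ be exact, and let $q$ be a quasi-cocycle into a mixing, weakly-$\ell^2$ orthogonal representation of $\G$. Let $B,C\subseteq pMp$ be commuting von Neumann subalgebras such that $B$ is diffuse and $C$ contains unitaries satisfying \eqref{gap}. Put $N=B\vee C$. Then, for every $a\in M$,
\[
\|E_N(au_ga)\|_2\to0\qquad\text{as }\|q(g)\|\to\infty.
\]
\end{theorem}

\begin{proof}
By Kaplansky's density theorem we may assume that $a\in\mathbb C[\G]$. By \eqref{equiv} it then suffices to treat $a=1$. Fix $\ve>0$.

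If $y_n\in(B)_1$, then $\zeta_n=y_n-P_{\ball_n}y_n$ is tempered by Lemma \ref{far}, and so $\|\zeta_n\|_2^2=\langle y_n,\zeta_n\rangle\to0$ by Lemma \ref{orth}. As the sequence $(y_n)$ was arbitrary, there is $R>0$ such that
\[
\|y-P_{\ball_R}y\|_2<\ve\qquad\text{for all }y\in(B)_1.
\]
Let $L_n$ be finite sets increasing to $\G$. Since $B$ is diffuse, it contains unitaries $b_n$ with $\|P_{L_n}b_n\|_2<\ve$. Hence there are finite sets $S_n\subset\ball_R\setminus L_n$ such that $\xi_n=P_{S_n}b_n$ satisfies $\|b_n-\xi_n\|_2<2\ve$. Note that $\|\xi_n\|_2\le1$.

Let $g\in\G$ satisfy $\|q(g)\|>4R+6D$. By Lemma \ref{middle}, the sequence $(\xi_nu_g\xi_n)$ is tempered. We claim that
\begin{equation}\label{vanish}
\langle b_nxb_n,\xi_nu_g\xi_n\rangle\to0\qquad\text{for every }x\in N.
\end{equation}
If $x=bc$ with $b\in(B)_1$ and $c\in C$, then $b_nxb_n=(b_nbb_n)c$ and $b_nbb_n\in(B)_1$, so Lemma \ref{orth} applies. Such products span a $\|\cdot\|_2$-dense subspace of $N$, and $(\xi_nu_g\xi_n)$ is bounded in $\ell^2(\G)$. This proves \eqref{vanish}.

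Now take $x=E_N(u_g)\in(N)_1$. Since $b_n^*b_n=b_nb_n^*=p$, we have
\[
\|x\|_2^2=\langle x,u_g\rangle=\langle b_nxb_n,b_nu_gb_n\rangle.
\]
Write $b_nu_gb_n-\xi_nu_g\xi_n=(b_n-\xi_n)u_gb_n+\xi_nu_g(b_n-\xi_n)$. The inequality $|\langle y,y_1y_2\rangle|\le\|y\|\,\|y_1\|_2\|y_2\|_2$, applied with $y=b_nxb_n$, gives
\[
\big|\,\|x\|_2^2-\langle b_nxb_n,\xi_nu_g\xi_n\rangle\big|\le4\ve\qquad\text{for all }n.
\]
By \eqref{vanish}, $\|E_N(u_g)\|_2^2\le4\ve$ whenever $\|q(g)\|>4R+6D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $N=B\vee C$ has finite index in $pMp$. By Lemma \ref{index}, $N$ is non-amenable. By (F2) and symmetry, we may assume that $C$ is non-amenable. Let $r\in C$ be the central projection given by (F1). It is central in $N$, so $E_N$ restricts to $E_{Nr}$ on $rMr$. Thus $Nr=Br\vee Cr$ has finite index in $rMr$, and $Br$ is still diffuse. Replacing $p,B,C$ by $r,Br,Cr$, we may assume that $C$ contains unitaries satisfying \eqref{gap}.

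Let $q$ be an unbounded quasi-cocycle as in the definition of $\NC$. Take $a$ and $\delta$ from Lemma \ref{index}, and put $\phi(g)=\|E_N(au_ga)\|_2^2$. Then $\phi(g^{-1})=\phi(g)\le\|a\|^4$, and $\phi(g)\to0$ as $\|q(g)\|\to\infty$ by Theorem \ref{decay}. Since $q$ is unbounded, \eqref{equiv} allows us to choose $g_1,g_2,\ldots\in\G$ inductively so that $\phi(g_i^{-1}g_j)\le\delta/2$ for all $i<j$. Then \eqref{lower} yields
\[
\delta\le\frac{\|a\|^4}m+\frac\delta2\qquad\text{for all }m\ge1,
\]
a contradiction.

Finally, a decomposition $M=B\,\bar\otimes\,C$ with $B$ and $C$ diffuse would give $[M:B\vee C]=1$. So $M$ is prime.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ckp}]
Combine Proposition \ref{reduction} with Theorem \ref{main}. For the last assertion, note that $L(\Omega\times\Sigma)=L(\Omega)\,\bar\otimes\,L(\Sigma)$ and that infinite groups have diffuse von Neumann algebras.
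\end{proof}

\subsection{Further results}
Acylindrically hyperbolic groups are non-amenable and have unbounded quasi-cocycles into their regular representations \cite{HO13,Os16}, so they belong to $\NC$. Hence Theorem \ref{main} applies to examples for which no decomposition as an iterated extension is needed.

\begin{cor}
The conclusions of Theorem \ref{main} hold for every exact acylindrically hyperbolic group. In particular, they hold for the mapping class groups $\mathrm{Mod}(S_{g,k})$ with $3g+k\ge4$, for $\mathrm{Out}(\mathbb F_n)$ with $n\ge2$, and for all infinite normal subgroups of these groups.
\end{cor}

\begin{proof}
The groups listed are acylindrically hyperbolic by \cite[Section 8 and Corollary 1.5]{Os16}. They are exact by \cite{Ham09,Ki08}, \cite{BGH22} and (F5).
\end{proof}

Apart from the examples, exactness entered only through (F4), in the proof of Lemma \ref{orth}. We do not know how to avoid it there, so the argument leaves \cite[Conjecture 8.2]{CKP14} open for non-exact groups.

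\end{document}
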